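# Rational maps with shrinking pullbacks are limits of hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational map is a limit of hyperbolic maps whenever the pullbacks of small discs centred on its Julia set shrink uniformly to zero, at any rate. If the Julia set is the whole sphere, the map lies in the support of the bifurcation measure. In particular, every Collet–Eckmann rational map is a limit of hyperbolic maps. This answers a question of Astorg, Gauthier, Mihalache and Vigny.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. Distances are spherical unless stated otherwise. A *pullback* of a domain $B$ by $f^n$ is a component of $f^{-n}(B)$.

### Previous results

Aspenberg [A1, A2] proved that a Misiurewicz map which is not a flexible Lattès map is a limit of hyperbolic maps. If $J=\hat{\mathbb C}$, these can be chosen with all critical points periodic. The strongest related results that I know are the following.

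* Misiurewicz maps with $J=\hat{\mathbb C}$, including flexible Lattès maps, lie in the support of the bifurcation measure $\mu_{\rm bif}$, and hence are limits of hyperbolic maps (Buff–Epstein [BE], Gauthier [G], Buff–Gauthier [BG]).
* If $J\ne\hat{\mathbb C}$, Rivera-Letelier's connecting lemma [R], combined with [A2], gives hyperbolic approximation for backward contracting maps. This covers the Collet–Eckmann and summability conditions. Aspenberg, Bylund and Cui [ABC] obtain a Lebesgue density statement for slowly recurrent Collet–Eckmann maps with $J\neq\hat{\mathbb C}$.
* If $J=\hat{\mathbb C}$, Astorg, Gauthier, Mihalache and Vigny [AGMV] treat Collet–Eckmann maps with simple critical points, under further hypotheses on backward expansion and on the depth and frequency of critical returns. They ask whether every Collet–Eckmann rational map is a limit of hyperbolic maps.
* Hyperbolic approximation holds for finitely renormalizable polynomials without neutral cycles (Kozlovski–van Strien [KS]) and for rational maps with Cantor Julia set (Peng–Yin–Zhai [PYZ]).

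### New results

**Definition.** The map $f$ is *shrinking* if there is $r>0$ such that
$$\theta_n:=\sup\{\operatorname{diam}W:\ W\text{ is a pullback of }B(x,r)\text{ by }f^j,\ x\in J,\ j\ge n\}\longrightarrow0 .$$

No rate is assumed. Critical points may be multiple and recurrent, and may have dense orbits.

**Theorem A.** *Every shrinking rational map $f$ is a limit of hyperbolic maps of the same degree. If $J=\hat{\mathbb C}$, then $f$ is a limit of maps all of whose critical points are periodic, and $[f]\in\operatorname{supp}\mu_{\rm bif}$.*

The following maps are known to be shrinking, so Theorem A applies to all of them.

1. Misiurewicz maps and, more generally, semi-hyperbolic maps [Ma].
2. Topological Collet–Eckmann maps, which are exactly those with $\theta_n\to0$ exponentially [PRS]. They include all Collet–Eckmann maps (as usual, parabolic cycles are excluded).
3. Maps without parabolic cycles such that $\sum_n|Df^n(v)|^{-1}<\infty$ for every critical value $v\in J$ [RS, Theorem A and the proof of Theorem II].
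4. Backward contracting maps without neutral cycles that are expanding away from the critical points [RS, Theorem A].

To my knowledge, when $J=\hat{\mathbb C}$ Theorem A is new already for general Collet–Eckmann maps. It follows from a more precise statement.

**Theorem B.** *Let $f$ be shrinking and not a flexible Lattès map. Let $c_1,\dots,c_m$ be its critical points in $J$, listed with multiplicity. For each $j$ choose a target $a_j$, which is either $c_j$ itself or a repelling periodic point.*

*Then there are maps $g$ arbitrarily close to $f$, with critical points $c_j(g)$ near $c_j$ and corresponding targets $a_j(g)$, such that for every $j$ either $g^n(c_j(g))=a_j(g)$ for some $n\ge1$, or $c_j(g)$ is attracted to the continuation of an attracting cycle of $f$.*

The proof uses the following rigidity theorem. For topological Collet–Eckmann maps it is due to Przytycki–Rohde [PR] and Haïssinsky [H]. The general case also uses the theory of box mappings, in the spirit of [CDKS].

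**Theorem C.** *Let $f$ be shrinking and not a flexible Lattès map. Then $f$ has no invariant line field on $J$. Every orientation-preserving homeomorphism that conjugates $f$ to a rational map, and is holomorphic on the Fatou set, is a Möbius map.*

The proof of Theorem B needs no transversality estimates. If it failed, there would be analytic curves of definite size, passing arbitrarily close to $f$, along which the combinatorics is constant. We show that every limit point of such curves is topologically conjugate to $f$. This contradicts Theorem C.

## 2. Quoted results

A *box map* is a holomorphic map $F:U\to V$ with the following properties:

* $U$ and $V$ are finite disjoint unions of simply connected hyperbolic domains, and $\overline U\subset V$;
* each component of $U$ is mapped properly onto a component of $V$;
* all critical points lie in $\mathcal K(F)=\bigcap_nF^{-n}(V)$.

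It is *smooth* if $U$ and $V$ each consist of smooth Jordan domains with disjoint closures. Slightly reducing $V$, and replacing $U$ by its preimage, makes any box map smooth without changing $\mathcal K(F)$. It is *non-renormalizable* if no periodic component of $\mathcal K(F)$ contains a critical point. In that case all periodic points are repelling, by the Schwarz lemma.

**Theorem 2.1** (Kozlovski–van Strien). *Let $F:U\to V$ be a smooth non-renormalizable box map.*

*(a) $\mathcal K(F)$ is totally disconnected.*

*(b) $F$ has no invariant line field on $\mathcal K(F)$.*

*(c) Let $H$ be an orientation-preserving conjugacy from $F$ to another smooth box map, which is a diffeomorphism on $\overline V\setminus U$. Then there is a quasiconformal conjugacy that agrees with $H$ on $V\setminus U$.*

This is a special case of the rigidity theorem for box mappings in [KS], in the form given in [CDKS, Theorem 6.1] and [DS, §6]. See also [QY, YZ, PT]. Since $U$ has finitely many components and $\overline U\subset V$, the "dynamically natural" hypotheses of [CDKS] hold and its Lattès exception cannot occur. In (c), the conjugacy $H$ provides the required combinatorial equivalence.

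Theorem 2.1 is not needed for topological Collet–Eckmann maps; see the remark after Lemma 3.3.

**Theorem 2.2** ([Mc, Lemma 3.16]). *If an invariant line field of $f$ is, almost everywhere on some nonempty open set contained in $J$, the conformal image of a constant line field, then $f$ is a flexible Lattès map.*

Call a map *strictly postcritically finite* if all its critical points land on repelling cycles.

**Theorem 2.3** ([BE, BG]). *Strictly postcritically finite maps lie in $\operatorname{supp}\mu_{\rm bif}$. Every Lattès map is a limit of strictly postcritically finite maps that are not Lattès maps.*

We also use an elementary fact. Let $\psi:\mathbb D\to\mathbb D$ be proper of degree at most $N$, and let $0<t<1$. Then
$$\text{connected subsets of }\{|\psi|\le t\}\text{ have hyperbolic diameter at most }2N\operatorname{dist}_{\mathbb D}(0,t^{1/N}).\tag{2.1}$$
Indeed, at each point of this set, some Blaschke factor of $\psi$ has modulus at most $t^{1/N}$.

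## 3. A puzzle for shrinking maps

From now on $f$ is shrinking. By definition,
$$A\text{ connected},\quad f^n(A)\subset B(x,r),\quad x\in J\quad\Longrightarrow\quad\operatorname{diam}A\le\theta_n.\tag{3.1}$$
Treating finitely many small $n$ by compactness, we obtain *backward stability*: for every $\eta>0$ there is $\rho>0$ such that all pullbacks of discs $B(z,\rho)$ with $\operatorname{dist}(z,J)\le r/2$ have diameter less than $\eta$.

If a topological disc contains at most one critical value, each of its pullbacks by $f$ is a topological disc containing at most one critical point. So for small $\rho$ all the pullbacks above are simply connected. We always take $\rho\le r/2$ this small.

**Lemma 3.1.** *The Fatou set is a union of attracting basins.*

*Proof.* If $\operatorname{dist}(f^n(z),J)<r$, then $\operatorname{dist}(z,J)\le\theta_n$. Hence every Fatou orbit eventually stays at distance at least $r$ from $J$. This excludes parabolic basins. It also excludes rotation domains, which contain recurrent points arbitrarily close to $J$. Sullivan's theorem and the classification of Fatou components finish the proof. ∎

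The next lemma is a version, without any rate, of the construction of nice sets in [R, PRL]. As with the visual metrics of [HP], we measure a set by the size of a forward image.

**Lemma 3.2.** *For every finite $S\subset J$ and every $\varepsilon>0$ there is an open set $O\supset S$ with $f^{-1}(O)\subset O$, each of whose components is simply connected, meets $J$, and has diameter at most $\varepsilon$.*

*Proof.* We may assume that $\varepsilon$ is small. Choose $L\ge1$ with $\theta_L\le r/4$. Let $S'=\bigcup_{0\le j<L}f^{-j}(S)$, and let $s>0$ be a lower bound for the distances between its distinct points. Choose $n$ with $\theta_n<\min(\varepsilon,s/3)$. For $a\in S'$ choose a disc $B_a$ centred at $a$, of radius less than $s/3$, with $\operatorname{diam}f^n(B_a)\le r/4$. Put
$$O_0=\bigcup_aB_a,\qquad O_{i+1}=O_0\cup f^{-L}(O_i).$$

We claim that each component $A$ of $O_i$ meets $J$ and satisfies $\operatorname{diam}f^n(A)\le3r/4$. This holds for $i=0$. Suppose it holds for $i$, and let $A'$ be a component of $f^{-L}(O_i)$. Then $A'$ meets $J$, and (3.1) gives
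$$\operatorname{diam}A'<s/3,\qquad\operatorname{diam}f^n(A')\le\theta_L\le r/4 .$$
So $A'$ meets at most one $B_a$. A component of $O_{i+1}$ is therefore either one such $A'$, or one $B_a$ together with all the sets $A'$ that meet it. The claim follows.

By (3.1), the components of the increasing union $\bigcup_iO_i$ have diameter at most $\varepsilon$. Let $B'$ be a union of discs centred at the points of $S$, so small that $f^{-j}(B')\subset O_0$ for $0\le j<L$. Then $O'=\bigcup_{j\ge0}f^{-j}(B')$ is contained in $\bigcup_iO_i$. It has all the required properties except simple connectivity.

Let $O$ be the union of the small Jordan discs bounded by Jordan curves in $O'$. Thus we fill the holes of each component of $O'$. The filled components are simply connected, have diameter at most $\varepsilon$, and are nested or disjoint. Each component of $O$ is a directed union of them, so it is simply connected and has diameter at most $\varepsilon$.

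Finally, the Jordan curves may be chosen to avoid the critical values. The pullbacks by $f$ of the corresponding discs are small Jordan discs with boundary in $O'$. Hence $f^{-1}(O)\subset O$. ∎

Let $C$ be the set of critical points in $J$. Apply Lemma 3.2 with a set $S$ containing a point of $\omega(c)$ for each $c\in C$. Take $\varepsilon<r$ so small that $O$ contains no Fatou critical point and each component of $O$ contains at most one critical value. Put
$$K=\hat{\mathbb C}\setminus O .$$
This set is compact, nonempty and forward invariant. The orbit of each $c\in C$ visits $O$ infinitely often, so it lies entirely in $O$.

A *piece of depth $n$* is a component of $f^{-n}(O)$, and $P_n(x)$ denotes the one containing $x$. Pieces are simply connected, meet $J$, and are nested or disjoint. Those of depth $n$ have diameter at most $\theta_n$.

Call $x\in J$ *$(\rho,N)$-conical* if, for infinitely many $n$, the map $f^n$ has degree at most $N$ on the pullback of $B(f^n(x),\rho)$ containing $x$.

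**Lemma 3.3.** *There are constants $\rho,N$ and countably many box maps $F_i$, each a restriction of an iterate of $f$, with the following properties. Each $\mathcal K(F_i)$ is a totally disconnected subset of $J$. Every point of $J\setminus\bigcup_i\mathcal K(F_i)$ is $(\rho,N)$-conical.*

The $F_i$ are non-renormalizable, since no critical point in $J$ is periodic.

*Proof.* Put
$$Y_i=\{x\in J:\operatorname{dist}(f^n(x),K)\ge1/i\text{ for all }n\ge0\},\qquad X=\{x\in J:\omega(x)\cap K\ne\emptyset\}.$$
Then $J=X\cup\bigcup_iY_i$.

*The sets $Y_i$.* Each nonempty $Y=Y_i$ is compact and forward invariant. Choose $k\geq 1$ with $\theta_k<1/i$. Then $\overline{P_k(y)}\subset P_0(y)$ for $y\in Y$, and pulling back gives $\overline{P_{\ell+k}(y)}\subset P_\ell(y)$ for all $\ell$. Choose $\ell$ so large that pieces of depth $\ell$ meeting $Y$ contain no critical point outside $Y$. Define
$$F_i=f^k:\ \bigcup_{y\in Y}P_{\ell+k}(y)\longrightarrow\bigcup_{y\in Y}P_\ell(y).$$
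Both unions are finite by compactness. All critical values of $F_i$ lie in $Y$, and $Y\subset\mathcal K(F_i)$. So $F_i$ is a box map. Since pieces shrink, $\mathcal K(F_i)$ is totally disconnected and contained in $J$.

*The set $X$.* We use the standard first-entry arguments of puzzle theory. Fix $b$ such that $Q=\bigcup_{c\in C}P_b(c)$ has closure in $O$. Let $D=\prod_{c\in C}\deg_cf$. Choose $\rho<\operatorname{dist}(\overline Q,K)$ by backward stability, so that pullbacks of $\rho$-discs centred on $J$ have diameter less than the distance from $J\setminus Q$ to the critical set.

Let $x\in X$. Suppose first that its orbit avoids $Q$ from some time $n_0$ on. The pullbacks of $B(f^n(x),\rho)$ to $f^{n_0}(x)$ are univalent and shrink to a point. For large $n$, the degree of the pullback to $x$ is therefore $\deg_xf^{n_0}\le D$.

Now suppose that the orbit visits $Q$ infinitely often. Then it stays in $O$. We make two observations.

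(i) If $y$ is in the orbit and $y,\dots,f^{\ell-1}(y)\notin Q$, then $f^\ell$ has degree at most $d^b$ on $P_\ell(y)$. Indeed, a piece of depth at least $b$ containing a critical point lies in $Q$.

(ii) If $a\ge0$ is the first time that the orbit of $x$ enters a piece $T$, then $f^a$ has degree at most $D$ on the pullback of $T$ containing $x$. Indeed, let $T_j\ni f^j(x)$, $0\le j\le a$, be the successive pullbacks. If $T_i$ met $T_j$ with $i<j$, then $T_i\subset T_j$, and so $f^{i+a-j}(x)\in T$, contradicting the choice of $a$. Thus the $T_j$ are disjoint.

Since $\omega(x)$ meets the forward invariant set $K$, the orbit has arbitrarily long segments outside $Q$. By (i), for every $\ell$ it visits a piece $T$ of depth $\ell$ on which $f^\ell$ has degree at most $d^b$. Let $a$ be its first entry time to $T$, and let $n\ge a+\ell$ be minimal with $f^n(x)\in Q$. By (i) and (ii), $f^n$ has degree at most $N=Dd^{2b}$ on $P_n(x)$. Moreover $B(f^n(x),\rho)\subset P_0(f^n(x))$. Since $\ell$ is arbitrary, $x$ is $(\rho,N)$-conical. ∎

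**Remark.** For a topological Collet–Eckmann map, all points of $J$ are conical with uniform constants, by definition. In that case the family $(F_i)$ can be taken empty.

## 4. Rigidity

The following criterion is a variant of those of Heinonen–Koskela [HK] and Kozlovski–Shen–van Strien [KSS]. In it, discs are Euclidean and $|\cdot|$ denotes area when applied to sets.

**Lemma 4.1.** *Let $h:\mathbb C\to\mathbb C$ be an orientation-preserving homeomorphism, and let $Z_1,Z_2,\dots$ be closed sets. Assume the following.*

1. *On $Z_i$, the map $h$ agrees with a map $\Phi_i$ that is quasiconformal near $Z_i$ and satisfies $\bar\partial\Phi_i=0$ almost everywhere on $Z_i$.*
2. *There is $M$ such that every $x\notin\bigcup_iZ_i$ admits arbitrarily small $s$ with*
$$\big(\operatorname{diam}h(B(x,5s))\big)^2\le M\,|h(B(x,s))|.\tag{4.1}$$

*Then $h$ is quasiconformal.*

*Proof.* Let $R=(a,b)\times I$ be an open rectangle. By the $5r$-covering lemma there are disjoint discs $B_j\subset R$, of radii $s_j$, satisfying (4.1), such that the discs $5B_j$ cover $R\setminus\bigcup_iZ_i$. Put $Z_i'=(R\cap Z_i)\setminus\bigcup_{l<i}Z_l$.

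For almost every $y\in I$, every $\Phi_i$ is locally absolutely continuous on the part of $\ell_y=(a,b)\times\{y\}$ where it is defined. Project the connected set $h(\ell_y)$ to the line through its endpoints. This gives
$$|h(b+\mathrm iy)-h(a+\mathrm iy)|\le\sum_{j:\,5B_j\cap\ell_y\ne\emptyset}\operatorname{diam}h(5B_j)+\sum_i\int_{\ell_y\cap Z_i'}\|D\Phi_i\|\,dx .$$
By assumption 1, $\int_{Z_i'}\|D\Phi_i\|^2=|h(Z_i')|$. Integrating over $y$ and using (4.1) and Cauchy–Schwarz, we obtain
$$\begin{aligned}\int_I|h(b+\mathrm iy)-h(a+\mathrm iy)|\,dy&\le\sum_j10s_j\operatorname{diam}h(5B_j)+\sum_i|Z_i'|^{1/2}|h(Z_i')|^{1/2}\\&\le M_1|R|^{1/2}|h(R)|^{1/2},\end{aligned}$$
where $M_1$ depends only on $M$. The same estimate holds in the vertical direction.

Let $h_\delta(z)$ be the average of $h$ over the square $R_\delta(z)$ of side $\delta$ centred at $z$. The two estimates give
$$\|Dh_\delta(z)\|^2\le2M_1^2\,\delta^{-2}\,|h(R_\delta(z))| .$$
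By Fubini, the right side is bounded in $L^1_{\rm loc}$ as $\delta\to0$. Hence $h\in W^{1,2}_{\rm loc}$, and $h$ is differentiable almost everywhere by the Gehring–Lehto theorem. Letting $\delta\to0$ gives $\|Dh\|^2\le2M_1^2\operatorname{Jac}h$ almost everywhere. ∎

**Lemma 4.2.** *Let $h$ be an orientation-preserving conjugacy from $f$ to a rational map, and let $F:U\to V$ be one of the box maps of Lemma 3.3. Then $h$ agrees on $\mathcal K(F)$ with a map $\Phi$ that is quasiconformal near $\mathcal K(F)$ and satisfies $\bar\partial\Phi=0$ almost everywhere on $\mathcal K(F)$.*

*Proof.* Consider an isotopy starting at the identity and compactly supported in $V\setminus\overline U$. It lifts to each $F^{-n}(V\setminus\overline U)$, since $F^n$ is unbranched there. Extend the time-one maps by the identity elsewhere. The resulting map commutes with $F$ and fixes $\mathcal K(F)$ pointwise. It is a homeomorphism, because it preserves the components of each $F^{-n}(V)$ and their diameters tend to zero. We may precompose $h$ with any such map.

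Let $F':U'\to V'$ be a smooth restriction of $F$ with $\overline U\subset V'\Subset V$. Recall that a homeomorphism of smooth surfaces can be smoothed by an isotopy, relative to a closed set near which it is already a diffeomorphism.

First use the construction above to make $h$ a diffeomorphism near $\partial V'$. By the conjugacy equation, it is then also a diffeomorphism near $\partial U'$. Next use the same construction for $F'$ to make it a diffeomorphism on $\overline{V'}\setminus U'$. We obtain a conjugacy $H$ between smooth box maps, with $H=h$ on $\mathcal K(F)$.

Let $\Phi$ be given by Theorem 2.1(c). Then $\alpha=H^{-1}\circ\Phi$ commutes with $F'$ and is the identity on $V'\setminus U'$. Suppose that $\alpha$ is the identity outside $F'^{-n}(V')$, and let $P$ be a component of that set. The set $\overline P\setminus F'^{-n-1}(V')$ is connected and contains no critical point. On it $F'\circ\alpha=F'$, and $\alpha$ fixes $\partial P$. By uniqueness of lifts, $\alpha$ is the identity on it.

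By induction and density, $\Phi=H$. The Beltrami coefficient of $\Phi$ is $F'$-invariant, so it vanishes almost everywhere on $\mathcal K(F)$ by Theorem 2.1(b). ∎

**Proof of Theorem C.** *Line fields.* Let $\nu$ be an invariant line field on $J$, written as a Beltrami coefficient of modulus $0$ or $1$. By Theorem 2.1(b) it vanishes almost everywhere on each $\mathcal K(F_i)$. So it has a conical Lebesgue point $x\neq\infty$ with $|\nu(x)|=1$.

Let $W_n\ni x$ be the pullbacks of bounded degree, and let $\chi_n:(\mathbb D,0)\to(W_n,x)$ be Riemann maps with $\chi_n'(0)>0$. Along a subsequence, $(\chi_n-x)/\chi_n'(0)$ converges to a univalent map $\chi$, and $f^n\circ\chi_n$ converges to a map $\psi$. By (2.1), $\psi$ is not constant. Since $\operatorname{diam}W_n\to0$,
$$(f^n\circ\chi_n)^*\nu=\chi_n^*\nu\longrightarrow\chi^*(\nu(x))$$
locally in measure. On a disc where $\psi$ is univalent, it follows that $\psi^*\nu=\chi^*(\nu(x))$. This contradicts Theorem 2.2.

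*Conjugacies.* Let $h$ be as in the theorem, conjugating $f$ to $g$. We may assume that $h(\infty)=\infty$. We apply Lemma 4.1 with $Z_i=\mathcal K(F_i)\cap\mathbb C$. Its first assumption is Lemma 4.2. On the Fatou set, (4.1) holds with an absolute constant. It remains to prove (4.1) uniformly at $(\rho,N)$-conical points $x\neq\infty$.

Let $W\ni x$ be a pullback of $B=B(f^n(x),\rho)$ of degree at most $N$, with $n$ large. Uniformize $W,B,h(W),h(B)$ by $\mathbb D$, with base points $x$, $f^n(x)$ and their images under $h$. Then $f^n$ and $g^n$ become Blaschke products $\psi,\tilde\psi$ of degree at most $N$ fixing $0$. The restrictions of $h$ become homeomorphisms $H_W,H_B$ of $\mathbb D$ with
$$\tilde\psi\circ H_W=H_B\circ\psi .$$

The maps $H_B^{\pm1}$ are equicontinuous at $0$, uniformly in $x$ and $n$, by Koebe's theorem and the uniform continuity of $h^{\pm1}$. Write $\mathbb D_u=\{|z|<u\}$. By the Schwarz lemma, $\tilde\psi$ maps the connected set $H_W(\mathbb D_u)$ into $H_B(\mathbb D_u)$. Hence (2.1) shows that the maps $H_W$ are equicontinuous at $0$. By symmetry, so are their inverses.

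Choose $u,v\in(0,1)$, independent of $x$ and $n$, with
$$H_W(\mathbb D_u)\subset\mathbb D_{1/2},\qquad H_W(\mathbb D_{u/100})\supset\mathbb D_v .$$
Let $\chi,\tilde\chi$ be the Riemann maps of $W,h(W)$, and put $s=u|\chi'(0)|/20$. Koebe's theorems give $\chi(\mathbb D_{u/100})\subset B(x,s)$ and $B(x,5s)\subset\chi(\mathbb D_u)$, for Euclidean discs. Therefore $h(B(x,5s))$ has diameter at most $4|\tilde\chi'(0)|$, while $h(B(x,s))$ contains a disc of radius $v|\tilde\chi'(0)|/4$. This proves (4.1), and $s\to0$ as $n\to\infty$.

Thus $h$ is quasiconformal. Its Beltrami coefficient is invariant and supported on $J$, so it vanishes by the first part. Hence $h$ is Möbius. ∎

## 5. The parameter space

In Sections 5 and 6, $f$ is shrinking and is not a flexible Lattès map. It has $m\ge1$ critical points in $J$ and $q=2d-2-m$ in the Fatou set, counted with multiplicity. Rotate the sphere so that $\infty\in J$.

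By Lemma 3.1 there is an open set $\Omega$, compactly contained in the Fatou set, with $f(\overline\Omega)\subset\Omega$, which contains all Fatou critical points and all points at distance at least $r/4$ from $J$. One can take a high preimage of a trapping neighbourhood of the attracting cycles. Let $\Omega^+$ be a thin metric neighbourhood of $\overline\Omega$ with $f(\overline{\Omega^+})\subset\Omega$. If $J=\hat{\mathbb C}$, both sets are empty and the maps $\phi$ below can be ignored.

For $(g,\phi)\in\mathrm{Rat}_d\times H^\infty(\Omega^+)$ near $(f,\mathrm{id})$, consider the holomorphic equation
$$g\circ\phi-\phi\circ f=0\quad\text{in }H^\infty(\Omega^+).\tag{5.1}$$
Its derivative with respect to $\phi$ is $u\mapsto f'u-u\circ f$. Multiplication by $f'$ is Fredholm of index $-q$, and $u\mapsto u\circ f$ is compact. The full derivative therefore has index $2d+1-q=m+3$. By the implicit function theorem (Lyapunov–Schmidt reduction), the solutions form the zero set of finitely many holomorphic functions on a finite-dimensional manifold, with $m+3$ more variables than equations.

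Choose three distinct fixed points $p_1,p_2,p_3$ of some iterate $f^p$, and impose the three equations $g^p(p_i)=p_i$. Also mark the $m$ critical points of $g$ near $C$. This adds $m$ variables and $m$ equations, which prescribe the elementary symmetric functions of the marked points near each point of $C$.

We obtain an analytic subset $\Lambda\ni0$ of a ball $\mathbb B\subset\mathbb C^e$ centred at $0$, defined by $e-m$ equations. A parameter $\lambda\in\Lambda$ is determined by its data $f_\lambda,\phi_\lambda,c_1(\lambda),\dots,c_m(\lambda)$. These depend holomorphically on $\lambda$, with $f_0=f$ and $\phi_0=\mathrm{id}$.

We will reduce $\mathbb B$ several times. We may assume that $\phi_\lambda$ is injective on $\Omega$, and that $\phi_\lambda(\Omega)$ contains all points at distance at least $r/4$ from $J$. The critical points of $f_\lambda$ are the $c_j(\lambda)$ and the images under $\phi_\lambda$ of the Fatou critical points of $f$.

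Now construct $K$ as in Section 3, with $\varepsilon<\min(r/100,\operatorname{dist}(\Omega,J))$. Require also that $p_i$ is the only fixed point of $f^p$ in $B(p_i,10\varepsilon)$. Note that $\Omega\subset K$.

**Lemma 5.1.** *There is $\sigma>0$ such that, after reducing $\mathbb B$, for every $\lambda\in\Lambda$ and $z\in K$ there is a unique point $w=\iota_\lambda(z)$ satisfying*
$$\operatorname{dist}(f_\lambda^n(w),f^n(z))\le\sigma\ \text{ for all }n\ge0,\qquad f_\lambda^n(w)=\phi_\lambda(f^n(z))\ \text{ whenever }f^n(z)\in\Omega.\tag{5.2}$$
*It is holomorphic in $\lambda$, and continuous and injective in $z$. Moreover $f_\lambda\circ\iota_\lambda=\iota_\lambda\circ f$, and $\iota_\lambda\to\mathrm{id}$ uniformly as $\lambda\to0$. The local degree of $f_\lambda$ at $\iota_\lambda(z)$ is independent of $\lambda$.*

*Proof.* The compact set $K'=K\setminus\Omega$ contains no critical point and lies within $r/4$ of $J$. By backward stability, discs of a fixed radius pull back univalently along orbit segments in $K'$. By (3.1) and the Schwarz lemma, there is $L$ such that $|Df^L(z)|\ge4$ whenever $z,\dots,f^L(z)\in K'$.

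Choose $\sigma$, and then $\mathbb B$, so that $f_\lambda$ is injective on $B(z,2\sigma)$ for $z\in K'$. Require also that, for each segment as above, $f_\lambda^L$ is injective on $B(z,2\sigma)$, and its inverse is a $\frac12$-contraction of $\overline B(f^L(z),\sigma)$ into $B(z,\sigma)$.

If the orbit of $z$ first enters $\Omega$ at time $n$, pull $\phi_\lambda(f^n(z))$ back along the orbit by the local inverses of $f_\lambda$. If it never enters $\Omega$, take the limit of the corresponding pullbacks of $f^n(z)$. The errors sum geometrically over blocks of length $L$. Together with (5.1), this gives a solution of (5.2) that is holomorphic in $\lambda$ and tends to $z$ uniformly as $\lambda\to0$.

Uniqueness follows from local injectivity in the first case and from contraction in the second. It implies equivariance. It also implies continuity, because if $z_i\to z$, every limit point of $\iota_\lambda(z_i)$ satisfies (5.2) for $z$.

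Reduce $\mathbb B$ so that
$$\sup_{z\in K}\operatorname{dist}(\iota_\lambda(z),z)\le\tfrac12\min(\varepsilon,\sigma).\tag{5.3}$$
If $\iota_\lambda(z)=\iota_\lambda(z')$, the orbits of $z$ and $z'$ stay $\sigma$-close. If one of them avoids $\Omega$, uniqueness for $\lambda=0$ gives $z=z'$. Otherwise they eventually coincide, because $\phi_\lambda$ is injective. Equality then propagates backwards: use injectivity of $\phi_\lambda$ if both points are in $\Omega$, and local injectivity of $f$ if one is in $K'$.

The local degree is one for $z\in K'$. For $z\in\Omega$ it is constant by (5.1). ∎

Put $K_\lambda=\iota_\lambda(K)$.

**Lemma 5.2.** *A connected set disjoint from $K_\lambda$ has diameter at most $4\varepsilon$ and lies within $r/4$ of $J$.*

*Proof.* The second assertion holds because $K_\lambda\supset\phi_\lambda(\Omega)$. For the first, let $\operatorname{dist}(x,y)>4\varepsilon$. The set
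$$T=K\cap\{z:\varepsilon\le\operatorname{dist}(z,x)\le3\varepsilon\}$$
separates $x$ from $y$, since the components of $O$ have diameter at most $\varepsilon$.

By Borsuk's criterion, a compact subset of $\hat{\mathbb C}\setminus\{x,y\}$ separates $x$ from $y$ exactly when its inclusion in that space is not null-homotopic. By (5.3), $\iota_\lambda|_T$ is homotopic there to the inclusion. So $\iota_\lambda(T)$ also separates $x$ from $y$. ∎

## 6. Discs with constant combinatorics are small

For a holomorphic map $\gamma:\mathbb D\to\Lambda$, abbreviate $f_{\gamma(t)}$ to $f_t$, and similarly for the other data. Call $\gamma$ *frozen* if, for every $j$, every $n\ge0$ and every $z\in K$, the equation
$$f_t^n(c_j(t))=\iota_t(z)\tag{6.1}$$
holds either for all $t$ or for no $t$.

**Proposition 6.1.** *Suppose that $\lambda_n\to0$ and $\mu_n\to\mu\in\Lambda$, and that for each $n$ the parameters $\lambda_n,\mu_n$ lie in the image of one frozen disc. Then $\mu=0$.*

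*Proof.* **Step 1: a holomorphic motion over each frozen disc.** Let $E_\lambda=\bigcup_kf_\lambda^{-k}(K_\lambda)$, a completely invariant set. On a frozen disc, call a holomorphic map $w:\mathbb D\to\hat{\mathbb C}$ a *leaf of level $k$* if $f_t^k(w(t))\equiv\iota_t(z)$ for some $z\in K$.

We claim that exactly one leaf of level $k$ passes through each point of $f_t^{-k}(K_t)$. For $k=0$ this is Lemma 5.1. Assume it for $k$, and let $w$ be a leaf of level $k$. A critical value which meets $w$ at one parameter is itself a leaf of level $k$, and so equals $w$. For the marked critical points this holds because the disc is frozen, and for the others by (5.1).

The number of distinct points in $f_t^{-1}(w(t))$ is $d$ minus the total multiplicity of the critical points over $w(t)$. It is therefore constant. So these points form disjoint holomorphic graphs over $\mathbb D$, which proves the claim for $k+1$.

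A leaf of level $k$ is also a leaf of level $k+1$. Hence the leaves define an equivariant holomorphic motion of $E_t$. By Słodkowski's theorem it extends to a holomorphic motion of the sphere.

Write $f_n=f_{\lambda_n}$, $g_n=f_{\mu_n}$ and $g=f_\mu$. We obtain homeomorphisms $\pi_n$ of the sphere with
$$\pi_n\circ\iota_{\mu_n}=\iota_{\lambda_n},\qquad\pi_n(E_{\mu_n})=E_{\lambda_n},\qquad f_n\circ\pi_n=\pi_n\circ g_n\ \text{ on }\overline{E_{\mu_n}} .$$
We have no bound on their dilatations. However, $\pi_n$ moves points of $K_{\mu_n}$ by at most $\varepsilon$, and maps its complementary components to those of $K_{\lambda_n}$. Lemma 5.2 gives
$$\operatorname{dist}(\pi_n(y),y)\le9\varepsilon\quad\text{for all }y.\tag{6.2}$$

**Step 2: the $\pi_n$ are asymptotically conjugacies.** Fix $k$, and let $A$ be a connected set disjoint from $E_{\lambda_n}$. Lemma 5.2 applies to $f_n^k(A)$. Since $f_n^k\to f^k$, for $n$ large in terms of $k$ the set $f^k(A)$ lies in a disc $B(x,r)$ with $x\in J$. Thus $\operatorname{diam}A\le\theta_k$. Consequently the supremum $\delta_n$ of the diameters of such sets $A$ tends to zero.

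Let $W$ be a component of the complement of $\overline{E_{\mu_n}}$. The connected sets $f_n(\pi_n(W))$ and $\pi_n(g_n(W))$ are disjoint from $E_{\lambda_n}$. Their closures meet, because the conjugacy equation holds on $\partial W$. Hence $f_n\circ\pi_n$ and $\pi_n\circ g_n$ are everywhere $2\delta_n$-close.

Iterating this estimate and using (6.2), we find that for each fixed $k$ and all large $n$,
$$\operatorname{dist}\big(f^k(\pi_n(y)),g^k(y)\big)\le10\varepsilon\quad\text{for all }y.\tag{6.3}$$

**Step 3: a limiting semiconjugacy.** We show that $(\pi_n)$ is equicontinuous at every point $y$.

Suppose first that $g^k(y)\in\phi_\mu(\Omega)$ for some $k$. On a fixed small disc about $y$, for large $n$,
$$f_n^k\circ\pi_n=\phi_{\lambda_n}\circ\phi_{\mu_n}^{-1}\circ g_n^k .$$
So the $\pi_n$ are holomorphic there, and they form a normal family by (6.2).

Otherwise every $g^k(y)$ lies within $r/4$ of $J$. Given $k$, choose a disc $\Delta\ni y$ with $\operatorname{diam}g^k(\Delta)\le\varepsilon$. By (6.3) and (3.1), $\operatorname{diam}\pi_n(\Delta)\le\theta_k$ for large $n$. This proves equicontinuity.

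Pass to a subsequence with $\pi_n\to\pi$ uniformly. Then $\pi$ is onto, is $9\varepsilon$-close to the identity, and satisfies
$$f\circ\pi=\pi\circ g,\qquad\pi\circ\phi_\mu=\mathrm{id}\ \text{ on }\Omega .$$

The fibres of $\pi$ are connected. Indeed, let $\eta_n$ be the uniform distance from $\pi_n$ to $\pi$. The connected sets $\pi_n^{-1}(\overline B(x,\eta_n))$ contain $\pi^{-1}(x)$ and lie in $\pi^{-1}(\overline B(x,2\eta_n))$, so they converge to $\pi^{-1}(x)$. Since $\pi$ is closed, preimages of connected sets are connected. Applying this also to complements shows that preimages of topological discs are topological discs.

It follows that if $W$ is a pullback of a domain $B$ by $f^k$, then $\pi^{-1}(W)$ is a pullback of $\pi^{-1}(B)$ by $g^k$. Moreover,
$$\deg\big(g^k|_{\pi^{-1}(W)}\big)=\deg\big(f^k|_W\big).\tag{6.4}$$
To see this, take a disc $B'\subset B$ with $d^k$ pullbacks. Then $\pi^{-1}(B')$ has $d^k$ pullbacks, necessarily all of degree one. Count those contained in $\pi^{-1}(W)$.

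**Step 4: every fibre is a point.** Let $\Gamma=\pi^{-1}(x)$. By Lemma 3.3 there are three cases.

*The point $x$ is in the Fatou set.* If $x\in\Omega$, then $\phi_\mu(x)$ is an isolated point of the connected set $\Gamma$, so it is the whole fibre. In general some iterate of $g$ maps $\Gamma$ into such a fibre. So $\Gamma$ is finite, and hence a point. Near this point $f^k\circ\pi=\phi_\mu^{-1}\circ g^k$ for some $k$, so $\pi$ is holomorphic there.

*The point $x$ is $(\rho,N)$-conical.* Take conical times $k$ along which $f^k(x)$ converges to a point $x_*$. Let $B=B(x_*,\rho/2)$, and let $W_k\ni x$ be its pullback by $f^k$. Put $\widetilde W_k=\pi^{-1}(W_k)$.

For large $k$, the map $g^k:\widetilde W_k\to\pi^{-1}(B)$ is a proper map of topological discs, of degree at most $N$ by (6.4). It sends $\Gamma$ into the fixed compact set $\pi^{-1}(\overline B(x_*,\rho/4))$. By (2.1), the hyperbolic diameter of $\Gamma$ in $\widetilde W_k$ is bounded.

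Fix $y\in\partial\Gamma$. Koebe's theorem gives
$$\operatorname{diam}\Gamma\le\mathrm{const}\cdot\operatorname{dist}(y,\partial\widetilde W_k).$$
Since $W_k$ shrinks to $x$, every point outside $\Gamma$ is eventually outside $\widetilde W_k$. So the right side tends to zero, and $\Gamma$ is a point.

*The point $x$ is in $\mathcal K(F)$, where $F=f^k:U\to V$ is a box map from Lemma 3.3.* Consider
$$\widetilde F=g^k:\pi^{-1}(U)\to\pi^{-1}(V).$$
Its non-escaping set is $\pi^{-1}(\mathcal K(F))$, whose components are fibres of $\pi$. By (6.4), $\pi$ sends critical points of $\widetilde F$ to critical points of $F$. So $\widetilde F$ is a box map.

A periodic fibre containing a critical point would lie over a periodic critical point of $F$ in $J$, which is impossible. Thus $\widetilde F$ is non-renormalizable. By Theorem 2.1(a), $\Gamma$ is a point.

**Step 5: conclusion.** The map $\pi^{-1}$ is an orientation-preserving conjugacy from $f$ to $g$, holomorphic on the Fatou set. By Theorem C, $\pi$ is Möbius.

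Each $\pi(p_i)$ is a fixed point of $f^p$ within $9\varepsilon$ of $p_i$, so it equals $p_i$. Hence $\pi=\mathrm{id}$. It follows that $f_\mu=f$, that $c_j(\mu)=c_j(0)$, and that $\phi_\mu=\mathrm{id}$ on $\Omega$, and hence on $\Omega^+$. Therefore $\mu=0$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B.** If $m=0$ there is nothing to prove. Otherwise use the space $\Lambda$ above. Let $a_j(\lambda)$ be $c_j(\lambda)$ or the continuation of the chosen repelling point, according to the target. Reduce $\mathbb B$ so that the following hold for every $j$.

* If $a_j(0)\notin K$, then $a_j(\lambda)\notin K_\lambda$ for all $\lambda$.
* If $a_j(0)\in K$, then $a_j(\lambda)=\iota_\lambda(a_j(0))$ for all $\lambda$. In this case the target is repelling, since $C\cap K=\emptyset$, and the equality follows from uniqueness in (5.2).
* The point $a_j(\lambda)$ has at least three distinct preimages under some fixed iterate of $f_\lambda$. This is possible because $a_j(0)\in J$ is not exceptional.

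Call the index $j$ *settled* at $\lambda$ if, for some $n\ge1$,
$$f_\lambda^n(c_j(\lambda))=a_j(\lambda)\qquad\text{or}\qquad f_\lambda^n(c_j(\lambda))=\phi_\lambda(z)\ \text{ for some }z\in\Omega.\tag{7.1}$$
Let $k$ be the largest integer such that every neighbourhood of $0$ in $\Lambda$ contains a parameter with $k$ settled indices. We must show that $k=m$.

Suppose that $k<m$. Reduce $\mathbb B$ so that no parameter has more than $k$ settled indices. Choose $\lambda_n\to0$ with $k$ settled indices each.

Keep $k$ equations (7.1) satisfied at $\lambda_n$, one for each settled index, with their times and points $z$ fixed. They define an analytic subset of $\Lambda$ of dimension at least $m-k\ge1$ at $\lambda_n$. Cutting by an affine subspace, we find in it an irreducible curve $V_n\ni\lambda_n$ that is closed in $\mathbb B$.

The curve $V_n$ is connected and not compact. For large $n$ it therefore contains a point $\mu_n$ whose norm is half the radius of $\mathbb B$. Its normalization carries a nonconstant bounded holomorphic function, so there is a surjective holomorphic map $\gamma_n:\mathbb D\to V_n$.

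We claim that $\gamma_n$ is frozen. Suppose that
$$f_t^\ell(c_j(t))=\iota_t(z)\tag{7.2}$$
holds at $t=t_0$, where $z\in K$. We show that it holds for all $t$.

*Case 1: $j$ is one of the $k$ chosen indices.* If its equation has target $a_j$, then $a_j(t)$ is periodic for all $t$. By (7.2) at $t_0$, its cycle lies in $K_{t_0}$. So $a_j(0)\in K$ and $a_j(t)=\iota_t(a_j(0))$.

Thus, for either kind of equation, some iterate of $c_j(t)$ is identically $\iota_t(z')$ for a fixed $z'\in K$. Injectivity of $\iota_{t_0}$ now shows that, for large $i$,
$$f_t^{\ell+i}(c_j(t))\equiv\iota_t(f^i(z)).$$
The local degree of $f_t^i$ at $\iota_t(z)$ is constant. Hence, for $t$ near $t_0$, the point $\iota_t(z)$ is the only preimage of $\iota_t(f^i(z))$ near $\iota_{t_0}(z)$. So (7.2) holds near $t_0$, and therefore everywhere.

*Case 2: $j$ is not one of the chosen indices.* By maximality of $k$, it is settled nowhere on $V_n$. In particular, the orbit of $z$ avoids $\Omega$. Also, the maps $t\mapsto f_t^i(c_j(t))$, $i\ge1$, omit all iterated preimages of $a_j(t)$.

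After a local substitution $t=t_0+s^b$, three distinct such preimages are holomorphic functions of $s$. By Montel's theorem, the maps $t\mapsto f_t^i(c_j(t))$ are equicontinuous at $t_0$. Together with (5.3), this shows that $w=f_t^\ell(c_j(t))$ satisfies (5.2) for $z$ when $t$ is near $t_0$. By uniqueness, (7.2) holds near $t_0$, and therefore everywhere.

So the discs $\gamma_n$ are frozen. A subsequence of $(\mu_n)$ converges to a nonzero point of $\Lambda$, contradicting Proposition 6.1. Hence $k=m$. Orbits in $\phi_\lambda(\Omega)$ converge to continuations of attracting cycles of $f$, so the theorem follows. ∎

**Proof of Theorem A.** Suppose first that $f$ is not a flexible Lattès map. Apply Theorem B with $a_j=c_j$ for all $j$. Every critical point of the resulting maps is periodic or is attracted to an attracting cycle, so these maps are hyperbolic.

If $J=\hat{\mathbb C}$, then $f$ has no attracting cycle, so all critical points of the approximating maps are periodic. Choosing repelling targets instead gives strictly postcritically finite maps converging to $f$. By Theorem 2.3, $[f]\in\operatorname{supp}\mu_{\rm bif}$.

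Finally, by Theorem 2.3 a flexible Lattès map is a limit of strictly postcritically finite maps that are not Lattès maps. These are shrinking and have Julia set $\hat{\mathbb C}$. The conclusions hold for them and pass to the limit. ∎

## References

[A1] M. Aspenberg, *Perturbations of rational Misiurewicz maps*, arXiv:0804.1106.

[A2] M. Aspenberg, *Rational Misiurewicz maps for which the Julia set is not the whole sphere*, Fund. Math. 206 (2009).

[ABC] M. Aspenberg, M. Bylund, W. Cui, *Slowly recurrent Collet–Eckmann maps with non-empty Fatou set*, Proc. London Math. Soc. 128 (2024).

[AGMV] M. Astorg, T. Gauthier, N. Mihalache, G. Vigny, *Collet, Eckmann and the bifurcation measure*, Invent. Math. 217 (2019).

[BE] X. Buff, A. Epstein, *Bifurcation measure and postcritically finite rational maps*, in *Complex Dynamics: Families and Friends*, A K Peters, 2009.

[BG] X. Buff, T. Gauthier, *Perturbations of flexible Lattès maps*, Bull. Soc. Math. France 141 (2013).

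[CDKS] T. Clark, K. Drach, O. Kozlovski, S. van Strien, *The dynamics of complex box mappings*, Arnold Math. J. 8 (2022).

[DS] K. Drach, D. Schleicher, *Rigidity of Newton dynamics*, Adv. Math. 408 (2022).

[G] T. Gauthier, *Strong bifurcation loci of full Hausdorff dimension*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

[H] P. Haïssinsky, *Rigidity and expansion for rational maps*, J. London Math. Soc. 63 (2001).

[HK] J. Heinonen, P. Koskela, *Definitions of quasiconformality*, Invent. Math. 120 (1995).

[HP] P. Haïssinsky, K. Pilgrim, *Coarse expanding conformal dynamics*, Astérisque 325 (2009).

[KS] O. Kozlovski, S. van Strien, *Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials*, Proc. London Math. Soc. 99 (2009).

[KSS] O. Kozlovski, W. Shen, S. van Strien, *Rigidity for real polynomials*, Ann. of Math. 165 (2007).

[Ma] R. Mañé, *On a theorem of Fatou*, Bol. Soc. Brasil. Mat. 24 (1993).

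[Mc] C. McMullen, *Complex Dynamics and Renormalization*, Princeton University Press, 1994.

[PR] F. Przytycki, S. Rohde, *Rigidity of holomorphic Collet–Eckmann repellers*, Ark. Mat. 37 (1999).

[PRL] F. Przytycki, J. Rivera-Letelier, *Statistical properties of topological Collet–Eckmann maps*, Ann. Sci. Éc. Norm. Supér. 40 (2007).

[PRS] F. Przytycki, J. Rivera-Letelier, S. Smirnov, *Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps*, Invent. Math. 151 (2003).

[PT] W. Peng, L. Tan, *Combinatorial rigidity of multicritical maps*, arXiv:1105.0497.

[PYZ] W. Peng, Y. Yin, Y. Zhai, *Density of hyperbolicity for rational maps with Cantor Julia sets*, Ergodic Theory Dynam. Systems 32 (2012).

[QY] W. Qiu, Y. Yin, *Proof of the Branner–Hubbard conjecture on Cantor Julia sets*, Sci. China Ser. A 52 (2009).

[R] J. Rivera-Letelier, *A connecting lemma for rational maps satisfying a no-growth condition*, Ergodic Theory Dynam. Systems 27 (2007).

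[RS] J. Rivera-Letelier, W. Shen, *Statistical properties of one-dimensional maps under weak hyperbolicity assumptions*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

[YZ] Y. Yin, Y. Zhai, *No invariant line fields on Cantor Julia sets*, Forum Math. 22 (2010).
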